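\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[vmargin=1in,hmargin=1.25in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{stepx}{Step}
\newenvironment{step}[1]{\renewcommand\thestepx{#1}\stepx}{\endstepx}
\newtheorem{casex}{Case}
\newenvironment{case}[1]{\renewcommand\thecasex{#1}\casex}{\endcasex}
\newtheorem*{restateA}{Theorem \ref{maintheorem:growth}}
\newtheorem*{restateB}{Theorem \ref{maintheorem:top}}
\newtheorem*{restateC}{Theorem \ref{maintheorem:general}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
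\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cI{\mathcal{I}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cP{\mathcal{P}}
\newcommand\cV{\mathcal{V}}
\newcommand\oA{\overline{A}}
\newcommand\oX{\overline{X}}
\newcommand\oP{\overline{P}}
\newcommand\pH{{}^{\mathfrak p}\mathcal{H}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}

\title[Homology growth in the congruence tower]{Homology growth in the congruence tower of the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $k$th Betti number of the level $\ell$ subgroup of the genus $g$ mapping class group
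grows linearly with the index if and only if $3g-3 \leq k \leq 4g-5$, and we find its exact asymptotics in the top degree.
This determines the degrees in which the Torelli group has nonzero $L^2$-homology over $\Sp_{2g}(\Z)$.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

This paper measures the unstable homology of the Torelli group and of the finite-index subgroups of the
mapping class group that approximate it. Let $\Mod_g$ be the mapping class group of a closed surface of genus $g \geq 2$.
The {\em Torelli group} $\cI_g$ is the kernel of $\Mod_g \rightarrow \Sp_{2g}(\Z)$, and the
{\em level $\ell$ subgroup} $\Mod_g(\ell)$ is the kernel of $\Mod_g \rightarrow \Sp_{2g}(\Z/\ell)$. Thus
$\cI_g$ is the intersection of the $\Mod_g(\ell)$.

\subsection{Stable and unstable homology}

In low degrees, the rational homology of these groups is now understood. Minahan--Putman used their presentations
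of representations \cite{MinahanPutmanPresentations} to calculate $\HH_2(\cI_g;\Q)$ in large genus \cite{MinahanPutmanH2}.
Gaifullin \cite{GaifullinFinite} then showed that for $k \leq g-2$ the group $\HH_k(\cI_g;\Z)$ is finitely generated and
$\HH_k(\cI_g;\Q)$ is an algebraic representation of $\Sp_{2g}(\Z)$. By Kupers--Randal-Williams \cite{KupersRandalWilliams},
this determines $\HH_k(\cI_g;\Q)$ for $g \gg k$. Also, Putman \cite{PutmanLevel} proved that
$\HH_k(\Mod_g(\ell);\Q)$ does not depend on $\ell$ for $g \gg k$.

In high degrees much less is known. The group $\cI_g$ has cohomological dimension $3g-5$, and its homology is infinitely
generated in degrees $2g-3 \leq k \leq 3g-5$; see \cite{BestvinaBuxMargalit, GaifullinInfinite}. The rational homology of $\Mod_g(\ell)$
vanishes above degree $4g-5$ by Harer \cite{Harer}, and Fullarton--Putman \cite{FullartonPutman} showed that in degree $4g-5$ it is large.

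\subsection{Growth}

The Betti numbers of $\Mod_g(\ell)$ are at most a constant times its index. We ask when they attain this rate of growth.

\begin{definition}
For $g \geq 2$ and $k \geq 0$, set
\[\beta_k(g) = \lim_{\ell \rightarrow \infty} \frac{\dim \HH_k(\Mod_g(\ell);\Q)}{|\Sp_{2g}(\Z/\ell)|}.\]
\end{definition}

By L\"uck's approximation theorem (Theorem \ref{theorem:luck} below), this limit exists. It is the $k$th $L^2$-Betti number
of a classifying space for $\cI_g$ with respect to its $\Sp_{2g}(\Z)$-action. Our main result is:

\begin{maintheorem}
\label{maintheorem:growth}
For all $g \geq 2$ and $k \geq 0$, the number $\beta_k(g)$ is rational. It is positive if and only if $3g-3 \leq k \leq 4g-5$.
\end{maintheorem}

Thus in each of these $g-1$ degrees the Betti numbers of $\Mod_g(\ell)$ have order of magnitude $\ell^{2g^2+g}$, and in
all other degrees they are of smaller order.

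\begin{remark}
The Euler characteristic of $\Mod_g$ is nonzero \cite{HarerZagier}, so some $\beta_k(g)$ had to be positive. For $g \geq 3$ we
know of no earlier result that says which. For a tower of finite-index normal subgroups of $\Mod_g$ with {\em trivial} intersection,
it follows from McMullen's work \cite{McMullen} that linear growth occurs only in degree $3g-3$. The other $g-2$ degrees in
Theorem \ref{maintheorem:growth} are therefore caused by the Torelli group.
\end{remark}

\subsection{The top degree}

In degree $4g-5$ we can evaluate the limit:

\begin{maintheorem}
\label{maintheorem:top}
For all $g \geq 2$, we have
\[\beta_{4g-5}(g) = \frac{(5+\sqrt{35})^g + (5-\sqrt{35})^g}{g \cdot 120^g}.\]
\end{maintheorem}

\begin{remark}
For a prime $p$, the lower bound of Fullarton--Putman on the top Betti number of $\Mod_g(p)$ is
$|\Sp_{2g}(\F_p)|/g(p^{2g}-1)$; see also \cite{BrendleBroaddusPutman}. Theorem \ref{maintheorem:top} shows that
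as $p \rightarrow \infty$ the true value is larger by a factor of order $p^{2g}$.
\end{remark}

\begin{remark}
For $g=2$ the formula gives $1/240 = -\chi(\Mod_2)$, as it must. For $g=3$, since $\chi(\Mod_3) = 1/1008$ we get
$\beta_7(3) = 13/51840$ and $\beta_6(3) = 451/362880$.
\end{remark}

\subsection{Other varieties}

The vanishing in Theorem \ref{maintheorem:growth} has little to do with curves. For $\ell \geq 3$, let $\cA_g[\ell]$ be the moduli
space of $g$-dimensional principally polarized complex abelian varieties with a symplectic level $\ell$ structure.
If $3$ divides $\ell$, then $\cA_g[\ell]$ is a finite unramified cover of $\cA_g[3]$. Let $n_{\ell}$ be its degree.

\begin{maintheorem}
\label{maintheorem:general}
Let $Y$ be a smooth quasi-projective variety of dimension $n$ with a quasi-finite morphism to $\cA_g[3]$. Let
$Y_{\ell}$ be the pullback to $Y$ of the cover $\cA_g[\ell]$. Then $\dim \HH_k(Y_{\ell};\Q) = o(n_{\ell})$ for $k<n$.
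\end{maintheorem}

If $Y$ is affine, as for the hyperelliptic locus, it follows that linear growth can only occur in degree $n$.

\subsection{Method and earlier work}

The first Chern class of the Hodge bundle is a bounded cohomology class, so it acts trivially on $L^2$-cohomology. On the other hand, it
satisfies the hard Lefschetz theorem. That these two facts force vanishing away from the middle degree is Gromov's idea \cite{Gromov}.
We run his argument on finite covers. There the decomposition theorem is available, so the argument works for perverse sheaves on
the noncompact space $\cA_g[3]$. Hard Lefschetz is used in a similar way on abelian varieties in \cite{BhattSchnellScholze}.
The vanishing theorems of Scholze \cite{Scholze} and Reinecke \cite{Reinecke} at infinite $p$-power level are $p$-adic relatives of
Theorem \ref{maintheorem:general}, and for levels $\ell = p^i$ their methods might give another proof of it.

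The vanishing theorem converts every Betti number $\beta_k(g)$ into a sum of {\em nonnegative} Euler characteristics, one for each
composition factor of a certain perverse sheaf. A single composition factor then gives linear growth. We find one in each degree
over the products of $g$ elliptic curves. These correspond to the splittings of homology that also underlie the classes in
\cite{GaifullinInfinite}. To detect our composition factors we use holomorphic forms on boundary strata, as in work of
Payne--Willwacher \cite{PayneWillwacher}.

\subsection{Final remarks}

Two things are left open. First, we have no closed formula for $\beta_k(g)$ when $g \geq 4$ and $3g-3 \leq k < 4g-5$. Second, we do not decide whether
$\HH_k(\cI_g;\Z)$ is finitely generated for $g-1 \leq k \leq 2g-4$. This is known for $g=3$ by \cite{GaifullinGenus3}.
The range in Theorem \ref{maintheorem:growth} is the known range $2g-3 \leq k \leq 3g-5$ of infinite generation shifted by
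the dimension $g$ of the locus of products of elliptic curves. This suggests a positive answer to the following:

\begin{question}
Is $\HH_k(\cI_g;\Z)$ finitely generated for all $k \leq 2g-4$?
\end{question}

\subsection{Notation and conventions}

Varieties are complex, and (co)homology is rational unless we say otherwise. Fix $g \geq 2$. Let
$\Gamma(\ell) < \Sp_{2g}(\Z)$ be the level $\ell$ congruence subgroup, and set
\[\Gamma = \Gamma(3) \quad \text{and} \quad A = \cA_g[3].\]
The group $\Gamma$ is torsion-free, and the smooth variety $A$ is a classifying space for it.
Since the limit $\beta_k(g)$ exists, we can calculate it using only levels divisible by $3$. From now on $\ell$ is such a level, and
$o(n_{\ell})$ refers to $\ell \rightarrow \infty$. For a space $Y$ over $A$, let $Y_{\ell}$ be its pullback along $\cA_g[\ell] \rightarrow A$.
Let $\cL_{\ell}$ be the local system $\Q[\Gamma/\Gamma(\ell)]$ on $A$. It has rank $n_{\ell}$.
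Finally, let $\lambda \in \HH^2(A) = \HH^2(\Gamma)$ be the first Chern class of the Hodge bundle.

\subsection{Outline}

Part \ref{part:vanishing} proves a vanishing theorem for perverse sheaves on $A$ and deduces Theorem \ref{maintheorem:general}.
Part \ref{part:moduli} applies it to the moduli space of curves. We prove Theorem \ref{maintheorem:growth} in
\S \ref{section:linear} and Theorem \ref{maintheorem:top} in \S \ref{section:top}.

\part{A vanishing theorem}
\label{part:vanishing}

We show in \S \ref{section:bounded} that cup product with $\lambda$ has small rank on large covers. In \S \ref{section:perverse} we compare
this with the hard Lefschetz theorem.

\section{Vanishing I: cup products with the Hodge class}
\label{section:bounded}

We use the approximation theorem in the following form, where $\dim_G$ is von Neumann dimension.

\begin{theorem}[{L\"uck \cite{Luck}; see \cite{ElekSzabo} for sequences that are not nested}]
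\label{theorem:luck}
Let $G_i$ be finite-index normal subgroups of a countable group $G$ such that each nontrivial element of $G$ lies in only finitely many $G_i$.
Let $\Phi$ be a finite matrix over $\Q[G]$. Let $\Phi_i$ and $\Phi^{(2)}$ be the maps it induces on powers of $\Q[G/G_i]$ and of $L^2(G)$. Then
\[\lim_{i \rightarrow \infty} \frac{\dim \ker \Phi_i}{[G:G_i]} = \dim_G \ker \Phi^{(2)}.\]
\end{theorem}

\begin{lemma}
\label{lemma:cup}
Let $Y$ be a space over $A$ that is homotopy equivalent to a finite complex. Then for all $k$, the rank of
$\lambda \cup - \colon \HH^k(Y_{\ell}) \rightarrow \HH^{k+2}(Y_{\ell})$ is $o(n_{\ell})$.
\end{lemma}
\begin{proof}
Assume that $Y$ is a finite ordered simplicial complex, and let $\widetilde{Y}$ be its $\Gamma$-cover. Meyer's signature cocycle
\cite{Meyer} is bounded and represents a nonzero multiple of $\lambda$. Thus $\lambda$ is represented by a bounded homogeneous cocycle
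$\tau\colon \Gamma^3 \rightarrow \Q$. Choose an equivariant map $\phi$ from the vertices of $\widetilde{Y}$ to $\Gamma$, and define cochains on $\widetilde{Y}$ by
\[c(v_0,v_1,v_2) = \tau(\phi(v_0),\phi(v_1),\phi(v_2)) \quad \text{and} \quad \eta(v_0,v_1) = \tau(1,\phi(v_0),\phi(v_1)).\]
The cocycle $c$ is $\Gamma$-invariant and represents $\lambda$ on $Y$. The cochain $\eta$ is bounded, and $\delta \eta = c$.

Let $\delta_j$ be the coboundary map in degree $j$, and consider
\[\Phi\colon C^k \oplus C^{k+1} \longrightarrow C^{k+1} \oplus C^{k+2}, \quad \Phi(z,w) = (\delta_k z,\ c \cup z + \delta_{k+1} w).\]
Both $\Phi$ and the $\delta_j$ are given by matrices over $\Q[\Gamma]$. On the cochains of $Y_{\ell}$, a cocycle $z$ extends to an element
of $\ker \Phi$ exactly when $c \cup z$ is a coboundary. The rank we want to bound is therefore
\begin{equation}
\label{eqn:rank}
\dim \ker \delta_k + \dim \ker \delta_{k+1} - \dim \ker \Phi.
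\end{equation}
On the square-summable cochains of $\widetilde{Y}$, {\em every} cocycle $z$ extends to an element of $\ker \Phi$. Indeed, we can
take $w = -\eta \cup z$, which is square-summable since $\eta$ is bounded. By additivity of von Neumann dimension, the $L^2$-version
of \eqref{eqn:rank} is $0$. Now apply Theorem \ref{theorem:luck}.
\end{proof}

\section{Vanishing II: perverse sheaves}
\label{section:perverse}

\subsection{Background}
\label{section:background}

We write $\pH^b$ for perverse cohomology. Let $f\colon X \rightarrow B$ be a projective morphism, with $X$ a rational homology manifold.
We need the following results of Beilinson--Bernstein--Deligne--Gabber \cite{BBD} and Saito \cite{Saito1, Saito2}.
\begin{itemize}
\item {\bf Decomposition}. We have $Rf_{\ast} \Q \cong \bigoplus_b \pH^b(Rf_{\ast} \Q)[-b]$, and each $\pH^b(Rf_{\ast} \Q)$ is semisimple.
\item {\bf Hard Lefschetz}. If $B$ is projective, $\alpha \in \HH^2(B)$ is ample, and $Q$ is a direct summand of
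$\pH^b(Rf_{\ast} \Q)$, then $\alpha^i\colon \HH^{-i}(B;Q) \rightarrow \HH^i(B;Q)$ is an isomorphism for $i \geq 0$.
\item {\bf Purity}. The decomposition holds in the derived category of mixed Hodge modules, and $\pH^b(Rf_{\ast} \Q)$ is pure of weight $b$.
A pure Hodge module is the direct sum of its parts with given strict support, and morphisms respect this decomposition. Morphisms between
pure Hodge modules of different weights are zero.
\end{itemize}

\subsection{Simple perverse sheaves}

\begin{definition}
A simple perverse sheaf on $A$ is {\em geometric} if it is a summand of some $\pH^b(Rf_{\ast} \Q)$, where $f\colon X \rightarrow A$ is projective and
$X$ is smooth. A bounded constructible complex $K$ on $A$ is {\em geometric} if all composition factors of all the $\pH^b(K)$ are geometric.
\end{definition}

Shifts and cones of geometric complexes are geometric. For a constructible complex $K$, set $\chi(K) = \sum_i (-1)^i \dim \HH^i_c(A;K)$.
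Triangulating $A$ compatibly with $K$ shows that $\chi(K \otimes \cL_{\ell}) = n_{\ell} \chi(K)$. The key result of Part \ref{part:vanishing} is:

\begin{proposition}
\label{proposition:simple}
Let $P$ be a geometric simple perverse sheaf on $A$. Then for $i \neq 0$ we have $\dim \HH^i_c(A;P \otimes \cL_{\ell}) = o(n_{\ell})$.
\end{proposition}
\begin{proof}
Choose $f\colon X \rightarrow A$ and $b$ as in the definition, with $X$ connected. Let $\oA$ be the Baily--Borel compactification of $A$. The determinant of the Hodge bundle
extends to an ample line bundle on $\oA$ \cite{BailyBorel}, whose class we also call $\lambda$. Choose a smooth projective compactification $\oX$ of $X$
such that $f$ extends to $\oX \rightarrow \oA$ and $D = \oX \setminus X$ is a simple normal crossings divisor. Since $f$ is proper, $D$ is the preimage
of $\partial A = \oA \setminus A$.

Let $\oX_{\ell}$ be the normalization of $\oX$ in the cover $X_{\ell}$. It is projective. It has finite quotient singularities, so it is a rational homology manifold.
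Let $D_{\ell} \subset \oX_{\ell}$ be the preimage of $D$ and let $f_{\ell}\colon \oX_{\ell} \rightarrow \oA$ be the natural map.

\begin{step}{1}
The total dimension of $\HH^{\ast}(D_{\ell})$ is $o(n_{\ell})$.
\end{step}

Let $\gamma \in \Gamma$ be the monodromy around a component of $D$. If $\gamma$ were trivial, then by Griffiths's extension theorem
\cite[Theorem 9.5]{Griffiths} a general point of that component would map into $A$. It follows that $\gamma \neq 1$. As $\Gamma$ is torsion-free,
the order of $\gamma$ in $\Gamma/\Gamma(\ell)$ tends to infinity.

Let $m_{\ell}$ be the minimum of these orders over the components of $D$. Each point of $D$ has at most $n_{\ell}/m_{\ell}$ preimages in $D_{\ell}$. Triangulate $D$
such that all intersections of its components are subcomplexes. The open simplices lift to a decomposition of $D_{\ell}$ into $O(n_{\ell}/m_{\ell})$
open cells, which proves the step.

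\begin{step}{2}
Cup product with $\lambda$ has rank $o(n_{\ell})$ on $\HH^{\ast}(\oX_{\ell})$.
\end{step}

By Poincar\'e duality, the kernel of $\HH^{\ast}(\oX_{\ell}) \rightarrow \HH^{\ast}(X_{\ell})$ is a quotient of $\HH_{\ast}(D_{\ell})$. By Step 1 it has dimension
$o(n_{\ell})$. The step thus follows from Lemma \ref{lemma:cup} applied to $X$.

\begin{step}{3}
We prove the proposition.
\end{step}

The restriction of $Rf_{\ell \ast} \Q$ to $A$ is $(Rf_{\ast} \Q) \otimes \cL_{\ell}$. Let $\oP_{\ell}$ be the intermediate extension of $P \otimes \cL_{\ell}$ to $\oA$.
A semisimple perverse sheaf on $\oA$ has the intermediate extension of its restriction to $A$ as a summand. By the decomposition theorem, $\oP_{\ell}[-b]$ is therefore a summand of
$Rf_{\ell \ast} \Q$. This has two consequences:
\begin{itemize}
\item Up to a shift, $\HH^{\ast}(\oA;\oP_{\ell})$ is a $\lambda$-invariant summand of $\HH^{\ast}(\oX_{\ell})$. For $i>0$, hard Lefschetz bounds the dimensions of
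$\HH^{i}(\oA;\oP_{\ell})$ and $\HH^{-i}(\oA;\oP_{\ell})$ by the rank of $\lambda$. By Step 2, they are $o(n_{\ell})$.
\item By proper base change, $\HH^{\ast}(\partial A;\oP_{\ell})$ is up to a shift a summand of $\HH^{\ast}(D_{\ell})$. By Step 1, it has dimension $o(n_{\ell})$.
\end{itemize}
The proposition now follows from the exact sequence
\[\HH^{i-1}(\partial A;\oP_{\ell}) \longrightarrow \HH^i_c(A;P \otimes \cL_{\ell}) \longrightarrow \HH^i(\oA;\oP_{\ell}).\qedhere\]
\end{proof}

\subsection{Complexes}

\begin{proposition}
\label{proposition:complex}
Let $K$ be a geometric complex on $A$. Then for all $i$ we have
\[\dim \HH^i_c(A;K \otimes \cL_{\ell}) = n_{\ell} \cdot \chi(\pH^i(K)) + o(n_{\ell}).\]
In particular, every geometric perverse sheaf $P$ satisfies $\chi(P) \geq 0$.
\end{proposition}
\begin{proof}
Let $P$ be a geometric perverse sheaf. By induction on its length, the conclusion of Proposition \ref{proposition:simple} holds for $P$.
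Since $\chi(P \otimes \cL_{\ell}) = n_{\ell} \chi(P)$, it follows that $\HH^0_c(A;P \otimes \cL_{\ell})$ has dimension $n_{\ell} \chi(P) + o(n_{\ell})$.
For general $K$, use the spectral sequence
\[\HH^a_c(A;\pH^b(K) \otimes \cL_{\ell}) \Longrightarrow \HH^{a+b}_c(A;K \otimes \cL_{\ell}).\]
It has a bounded number of nonzero terms, and those outside the column $a=0$ have dimension $o(n_{\ell})$. Every differential thus has rank $o(n_{\ell})$.
\end{proof}

We can now prove Theorem \ref{maintheorem:general}.

\begin{restateC}
Let $Y$ be a smooth quasi-projective variety of dimension $n$ with a quasi-finite morphism $t\colon Y \rightarrow A$. Then $\dim \HH_k(Y_{\ell}) = o(n_{\ell})$ for $k<n$.
\end{restateC}
\begin{proof}
Embed $Y$ in a smooth variety $X$ such that $X \setminus Y$ is a simple normal crossings divisor and $t$ extends to a projective morphism $X \rightarrow A$. The extension by zero of $\Q_Y$
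is resolved by the constant sheaves on $X$ and on the intersections of the boundary divisors. It follows that $Rt_{!} \Q$ is geometric.

Since $t$ is quasi-finite, $Rt_{!} \Q$ is a single sheaf in degree $0$ whose support has dimension at most $n$. Thus $\pH^i(Rt_{!} \Q) = 0$ for $i>n$. By Poincar\'e duality,
\[\HH_k(Y_{\ell}) \cong \HH^{2n-k}_c(Y_{\ell}) = \HH_c^{2n-k}(A;Rt_{!} \Q \otimes \cL_{\ell}).\]
Now apply Proposition \ref{proposition:complex}.
\end{proof}

\part{The moduli space of curves}
\label{part:moduli}

In \S \ref{section:strata} we express $\beta_k(g)$ using a spectral sequence indexed by trees. The combinatorial \S \ref{section:cocycles} constructs cocycles
on trees, and we use these in \S \ref{section:linear} and \S \ref{section:top} to prove our remaining theorems.

\section{Moduli space I: strata}
\label{section:strata}

Let $X$ be the moduli space of genus $g$ curves of compact type with a symplectic level $3$ structure, and let $M \subset X$ be the locus of smooth curves.
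The variety $X$ is smooth of dimension $3g-3$, and taking Jacobians gives a projective morphism $f\colon X \rightarrow A$. By the Torelli theorem, its restriction
$t\colon M \rightarrow A$ is quasi-finite. The cover $M_{\ell}$ is a classifying space for $\Mod_g(\ell)$.

\subsection{Decompositions}

A {\em decomposition} is a set $\cD$ of nonzero symplectic subspaces of $\F_3^{2g}$ whose orthogonal direct sum is $\F_3^{2g}$. We call its elements {\em blocks}, and
the {\em genus} of a block is half its dimension. If the blocks have genera $h_1,\ldots,h_m$, then taking products gives a finite injective morphism
\[\cA_{h_1}[3] \times \cdots \times \cA_{h_m}[3] \longrightarrow A.\]
Let $S_{\cD}$ be its image. Distinct decompositions have distinct images. Set
\[\delta(\cD) = d(h_1) + \cdots + d(h_m), \quad \text{where $d(1) = 1$ and $d(h) = 3h-3$ for $h \geq 2$}.\]
Call $\cD$ {\em small} if all its blocks have genus at most $2$. In that case $\dim S_{\cD} = \delta(\cD)$.

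\begin{lemma}
\label{lemma:euler}
Let $\cD$ be small and let $\cV$ be a local system of rank $r$ on $S_{\cD}$. Then $\chi(\cV[\delta(\cD)]) = r |\chi(S_{\cD})|$.
Also, the sum of $|\chi(S_{\cD})|$ over all decompositions with $a_1$ blocks of genus $1$ and $a_2$ blocks of genus $2$, where $a_1+2a_2 = g$, is
\[\frac{|\Sp_{2g}(\F_3)|}{a_1!\, a_2!\, 12^{a_1}\, 1440^{a_2}}.\]
\end{lemma}
\begin{proof}
We have $\chi(\SL_2(\Z)) = -1/12$ and $\chi(\Sp_4(\Z)) = -1/1440$; see \cite{Harder}. Hence
\[\chi(\cA_1[3]) = -|\SL_2(\F_3)|/12 \quad \text{and} \quad \chi(\cA_2[3]) = -|\Sp_4(\F_3)|/1440.\]
Both spaces have odd dimension, so $\chi(S_{\cD})$ has sign $(-1)^{\delta(\cD)}$. This gives the first assertion. For the second, $\Sp_{2g}(\F_3)$ acts transitively on the
indicated decompositions, with stabilizers of order $a_1!\, a_2!\, |\SL_2(\F_3)|^{a_1} |\Sp_4(\F_3)|^{a_2}$.
\end{proof}

\subsection{Marked trees}

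A {\em marked tree of type $\cD$} is a tree $T$ whose vertices are the blocks of $\cD$ together with some unlabeled vertices of valence at least $3$. We call the
latter {\em rational}. Let $|T|$ be the number of edges and let $\det T$ be the top exterior power of the vector space spanned by the edges. Contracting an edge $e$ and adding
the labels of its endpoints gives a marked tree $T/e$. Here a rational vertex has label $0$.

The dual graph of a point of $X$ is a marked tree. Let $X_T^{\circ}$ be the locus with dual graph $T$ and let $X_T$ be its closure. The complement $X \setminus M$ is
a simple normal crossings divisor whose nonempty $s$-fold intersections are the $X_T$ with $|T|=s$. Each $X_T$ is the product over the vertices of $T$ of
moduli spaces of pointed curves of compact type with level structure.

On $X_T^{\circ}$, the map $f$ remembers the components of positive genus up to finite ambiguity and forgets the positions of the nodes.
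For $T$ of type $\cD$, we therefore have:
\begin{itemize}
\item[(S1)] The image $f(X_T)$ has dimension $\delta(\cD)$, and the nonempty fibers of $f|_{X_T^{\circ}}$ have dimension $\dim X_T - \delta(\cD)$.
\item[(S2)] If $\cD$ is small, then $f(X_T) = S_{\cD}$ and the fibers of $f|_{X_T}$ are connected.
\item[(S3)] If all blocks have genus $1$, then $X_T \rightarrow S_{\cD}$ is smooth and projective.
\end{itemize}

\subsection{The spectral sequence}

The extension by zero of $\Q_M$ to $X$ has a resolution whose term in degree $s$ is $\bigoplus_{|T|=s} \Q_{X_T} \otimes \det T$. The component of the
differential from $T/e$ to $T$ is the restriction map tensored with $e \wedge -$. Pushing forward to $A$ gives a spectral sequence of mixed Hodge modules
\begin{equation}
\label{eqn:spectral}
E_1^{s,b} = \bigoplus_{|T|=s} \pH^b(Rf_{\ast} \Q_{X_T}) \otimes \det T \Longrightarrow \pH^{s+b}(Rt_{!} \Q).
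\end{equation}

\begin{lemma}
\label{lemma:formula}
We have
\[|\Sp_{2g}(\F_3)| \cdot \beta_k(g) = \sum_{s+b = 6g-6-k} \chi(E_2^{s,b}).\]
Each $E_2^{s,b}$ is semisimple, and all its summands have nonnegative Euler characteristic.
\end{lemma}
\begin{proof}
The term $E_1^{s,b}$ is semisimple, geometric, and pure of weight $b$. The differential $d_r$ changes $b$ for $r \geq 2$, so it vanishes. Thus $E_2 = E_{\infty}$. Since
\[\HH_k(\Mod_g(\ell)) \cong \HH_c^{6g-6-k}(A;Rt_{!} \Q \otimes \cL_{\ell}) \quad \text{and} \quad |\Sp_{2g}(\Z/\ell)| = n_{\ell} |\Sp_{2g}(\F_3)|,\]
the lemma follows from Proposition \ref{proposition:complex}.
\end{proof}

\section{Moduli space II: cocycles on trees}
\label{section:cocycles}

Fix a decomposition $\cD$ and number its blocks $1,\ldots,m$. All trees in this section have type $\cD$ and are rooted at $1$.

\subsection{Increasing trees}

A {\em spanning tree} is a marked tree with no rational vertices. It has $m-1$ edges. In a spanning tree $T$, let $e_j$ be the edge joining $j \geq 2$ to its parent, and set
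\[o(T) = e_2 \wedge \cdots \wedge e_m \in \det T.\]
Say that $T$ is {\em increasing} if each vertex $j \geq 2$ is larger than its parent.

The marked trees of type $\cD$ with $m$ edges are those with exactly one rational vertex. Let $U$ be such a tree. Let $u_1 < \cdots < u_r$ be the neighbors of its rational vertex,
so $r \geq 3$. Let $\epsilon_i$ be the edge from the rational vertex to $u_i$, and set $U_i = U/\epsilon_i$. These are the only spanning trees of type $\cD$ obtained from $U$ by contracting an edge.

\begin{lemma}
\label{lemma:increasing}
Either no $U_i$ is increasing, or the increasing ones are exactly $U_1$ and $U_2$. In the latter case:
\begin{itemize}
\item for $i = 1,2$, the parent of each of $u_3,\ldots,u_r$ in $U_i$ is $u_i$, and every other vertex has the same parent in $U_1$ and $U_2$; and
\item $\epsilon_1 \wedge o(U_1) + \epsilon_2 \wedge o(U_2) = 0$ in $\det U$.
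\end{itemize}
\end{lemma}
\begin{proof}
Let $u_p$ be the parent of the rational vertex. In $U_p$, the vertex $u_p$ is the parent of all the other $u_j$. In $U_i$ for $i \neq p$, the vertex $u_p$ is the parent of $u_i$, which is
the parent of the remaining $u_j$. So if $U_i$ is increasing, then $p=1$ and $i \in \{1,2\}$. When $p=1$, the trees $U_1$ and $U_2$ differ only as in the first bullet point,
and one is increasing if and only if the other is. The wedge $o(U_2)$ is obtained from $o(U_1)$ by replacing $\epsilon_2$ with $\epsilon_1$, which gives the second bullet point.
\end{proof}

\subsection{Counting cocycles}

Let $Z(\cD)$ be the space of functions $c$ that assign to each spanning tree $T$ an element $c(T) \in \det T$ and satisfy
\begin{equation}
\label{eqn:cocycle}
\epsilon_1 \wedge c(U_1) + \cdots + \epsilon_r \wedge c(U_r) = 0
\end{equation}
for all $U$ as above. The following is a form of Arnold's calculation of the top cohomology of the pure braid group \cite{Arnold}.

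\begin{lemma}
\label{lemma:count}
The space $Z(\cD)$ has dimension $(m-1)!$.
\end{lemma}
\begin{proof}
There are $(m-1)!$ spanning trees that are paths starting at the root. We will show that evaluation on these paths is an isomorphism.

By Lemma \ref{lemma:increasing}, the function that equals $o(T)$ on increasing trees and $0$ on other trees lies in $Z(\cD)$. It is nonzero on exactly one of our paths.
Renumbering the blocks $2,\ldots,m$ gives such a function for each path, so evaluation is surjective.

Now assume that $c \in Z(\cD)$ vanishes on all our paths. Any other spanning tree $T$ has a vertex $u$ with two children $u'$ and $u''$. Replace the edges $uu'$ and $uu''$ by a rational
vertex joined to $u$ and $u'$ and $u''$. The relation \eqref{eqn:cocycle} for this tree expresses $c(T)$ in terms of the values of $c$ on two trees in which the sum of the distances
from the vertices to the root is larger. By downward induction on this sum, $c=0$.
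\end{proof}

\section{Moduli space III: linear growth}
\label{section:linear}

Most of this section is spent on the following:

\begin{proposition}
\label{proposition:survive}
Let $\cD$ be a decomposition into $g$ blocks of genus $1$ and let $0 \leq q \leq g-2$. Then $E_2^{g-1,g+q}$ has a summand $\cV[g]$ with $\cV$ a nonzero local system on $S_{\cD}$.
\end{proposition}
\begin{proof}
Set $S = S_{\cD}$ and number the blocks $1,\ldots,g$. Choose a general point $a \in S$. It is a product of elliptic curves $C_1,\ldots,C_g$. For a marked tree $T$ of type $\cD$, let
$F_T = X_T \cap f^{-1}(a)$. By (S3), the variety $F_T$ is smooth and projective, and $\pH^{g+q}(Rf_{\ast} \Q_{X_T})$ is the $g$-fold shift of a local system on $S$ with fiber $\HH^q(F_T)$.

Let $\mathcal{Z}[g]$ be the kernel of $d_1$ on the part of $E_1^{g-1,g+q}$ indexed by the spanning trees of type $\cD$. The differential sends this part to the terms indexed by the trees
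$U$ of type $\cD$ with one rational vertex. Thus $\mathcal{Z}$ is a local system on $S$. Since $E_2^{g-1,g+q}$ is semisimple, it is enough to prove that $\mathcal{Z}[g]$ has nonzero image in it.

\begin{step}{1}
We construct a nonzero element $c$ of the fiber $\mathcal{Z}_a \otimes \C$ whose components have Hodge type $(q,0)$.
\end{step}

Set $v = g-q$, so $2 \leq v \leq g$. Call a spanning tree {\em admissible} if it is increasing and $v$ is the parent of each of $v+1,\ldots,g$. Admissible trees exist. In such a tree $T$,
the edges at $v$ are $e_v,\ldots,e_g$. Let $z_j \in C_v$ be the position of the node corresponding to $e_j$. The differences of these points define a surjective morphism
\[\pi_T = (z_{v+1}-z_v,\ldots,z_g-z_v)\colon F_T \longrightarrow C_v^q.\]
Fix a nonzero holomorphic $q$-form $\theta$ on $C_v^q$, taking $\theta = 1$ if $q=0$. Define
\[c(T) = \begin{cases}
[\pi_T^{\ast} \theta] \otimes o(T) & \text{if $T$ is admissible},\\
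0 & \text{otherwise}.
\end{cases}\]
For $T$ admissible, $[\pi_T^{\ast} \theta]$ is a nonzero element of $\HH^{q,0}(F_T)$. We must check that the $U$-component of $d_1 c$ vanishes for each tree $U$ with one rational vertex.
With the notation of \S \ref{section:cocycles}, this component is the sum of the restrictions to $F_U$ of the $\epsilon_i \wedge c(U_i)$. By Lemma \ref{lemma:increasing}, we can assume
that $U_1$ and $U_2$ are increasing, and only they can contribute.

\begin{case}{1}
$u_r \leq v$.
\end{case}

The vertices $v+1,\ldots,g$ have the same parents in $U_1$ and $U_2$, so either both trees are admissible or neither is. Assume both are. Since $r \geq 3$, the vertex $v$ is neither $u_1$ nor $u_2$.
Thus $\pi_{U_1}$ and $\pi_{U_2}$ agree on $F_U$, and the two terms cancel by Lemma \ref{lemma:increasing}.

\begin{case}{2}
$u_r > v$.
\end{case}

Assume that $U_i$ is admissible for some $i \in \{1,2\}$. The parent of $u_r$ in $U_i$ is $u_i$, so $u_i = v$. On the divisor $F_U \subset F_{U_i}$, the $r-1 \geq 2$ nodes of $C_v$ corresponding to the
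edges $\epsilon_j$ with $j \neq i$ have collided. It follows that $\pi_{U_i}(F_U)$ has dimension less than $q$, so $\pi_{U_i}^{\ast} \theta$ restricts to zero on $F_U$. Every term therefore vanishes.

\begin{step}{2}
The element $c$ is not in the image of $d_1$.
\end{step}

Let $T$ be admissible. The differential respects strict supports, and the trees that can contribute to the $T$-component of a boundary are the $T/e$. Fix an edge $e$ and set $Y = X_{T/e}$.
Let $\cP$ be the part of $\pH^{g+q}(Rf_{\ast} \Q_Y)$ with strict support $S$. It is enough to prove that the image of the map on fibers
\begin{equation}
\label{eqn:restriction}
\cP_a \longrightarrow \HH^q(Y \cap f^{-1}(a)) \longrightarrow \HH^q(F_T)
\end{equation}
is a Hodge structure with no $(q,0)$-part.

The tree $T/e$ has one vertex of genus $2$. A curve in $Y$ maps to $S$ exactly when it has a node that splits this vertex back into the two blocks at the ends of $e$.
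Thus $Y \cap f^{-1}(S)$ is a simple normal crossings divisor in $Y$, and the intersections $Y_J$ of its components are strata of type $\cD$.
Let $\iota$ be the inclusion of this divisor into $Y$.

The complex $\cP[-g-q]$ is a summand of $Rf_{\ast} \Q_Y$ supported on $S$. By adjunction and base change, its inclusion factors through $Rf_{\ast} \iota_{\ast} \iota^{!} \Q_Y$.
Dualizing the Mayer--Vietoris resolution shows that $\iota^{!} \Q_Y$ is an iterated extension of shifts of the Tate twists $\Q_{Y_J}(-|J|)$ with $|J| \geq 1$.
The map \eqref{eqn:restriction} thus factors through a mixed Hodge structure that is an iterated extension of subquotients of the
\[\HH^{\ast}(Y_J \cap f^{-1}(a))(-|J|) \quad \text{with $|J| \geq 1$}.\]
All Hodge types $(p,p')$ occurring in these satisfy $p,p' \geq 1$. The step follows, and with it the proposition.
\end{proof}

We can now prove our main theorem.

\begin{restateA}
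For all $g \geq 2$ and $k \geq 0$, the number $\beta_k(g)$ is rational. It is positive if and only if $3g-3 \leq k \leq 4g-5$.
\end{restateA}
\begin{proof}
Rationality is immediate from Lemma \ref{lemma:formula}. We have $\beta_k(g) = 0$ for $k<3g-3$ by Theorem \ref{maintheorem:general} applied to $M$, and for $k>4g-5$ by Harer's theorem \cite{Harer}.
Otherwise, write $k = 4g-5-q$ with $0 \leq q \leq g-2$. Then
\[6g-6-k = (g-1) + (g+q).\]
Proposition \ref{proposition:survive} gives a summand of $E_2^{g-1,g+q}$ for each decomposition into blocks of genus $1$, and these summands have distinct supports.
By Lemmas \ref{lemma:euler} and \ref{lemma:formula},
\[\beta_k(g) \geq \frac{1}{g!\, 12^g} > 0.\qedhere\]
\end{proof}

\section{Moduli space IV: the top degree}
\label{section:top}

The degree $k = 4g-5$ corresponds to the line $s+b = 2g-1$ in \eqref{eqn:spectral}. We first identify the $E_1$-page on and below this line.

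\begin{lemma}
\label{lemma:bottom}
We have $E_1^{s,b} = 0$ for $s+b<2g-1$, and
\[\bigoplus_{s+b=2g-1} E_1^{s,b} = \bigoplus_{\cD} \bigoplus_{T} \Q_{S_{\cD}}[\delta(\cD)] \otimes \det T.\]
Here $\cD$ ranges over the small decompositions and $T$ over the spanning trees of type $\cD$.
\end{lemma}
\begin{proof}
Let $T$ be any marked tree and let $P$ be a simple summand of $\pH^b(Rf_{\ast} \Q_{X_T})$, with support $S$. The Verdier dual of $P$ is a summand of
$\pH^{2 \dim X_T - b}(Rf_{\ast} \Q_{X_T})$ with the same support. For a general point $y \in S$, the fiber $X_T \cap f^{-1}(y)$ therefore has nonzero cohomology in degree
$2 \dim X_T - b - \dim S$.

Choose a stratum $X_{T'}^{\circ} \subset X_T$ that meets this fiber in a subset of full dimension. Let $\cD$ be the type of $T'$ and let $h_1,\ldots,h_m$ be the genera of its blocks.
Since $y$ is general, $S \subset f(X_{T'})$. By (S1), we get
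\[\dim S \leq \delta(\cD) \quad \text{and} \quad 2 \dim X_T - b - \dim S \leq 2 \dim X_{T'} - 2\delta(\cD).\]
As $\dim X_T - \dim X_{T'} = |T'|-|T|$, these imply that $b \geq 2(|T'|-|T|) + \delta(\cD)$. Now use the inequalities
\[|T'| \geq |T| \quad \text{and} \quad |T'| \geq m-1 \quad \text{and} \quad d(h) \geq 2h-1,\]
the last of which is an equality only for $h \leq 2$. We conclude that
\[|T| + b \geq (m-1) + \sum\nolimits_{i=1}^m (2h_i-1) = 2g-1.\]
Equality forces $T' = T$ to be a spanning tree of small type $\cD$, with $S = S_{\cD}$ and $b = \delta(\cD)$. For such a tree, (S2) shows that the part of
$\pH^{\delta(\cD)}(Rf_{\ast} \Q_{X_T})$ with strict support $S_{\cD}$ is $\Q_{S_{\cD}}[\delta(\cD)]$.
\end{proof}

\begin{restateB}
For all $g \geq 2$, we have
\[\beta_{4g-5}(g) = \frac{(5+\sqrt{35})^g + (5-\sqrt{35})^g}{g \cdot 120^g}.\]
\end{restateB}
\begin{proof}
By Lemma \ref{lemma:bottom}, on the line $s+b=2g-1$ the $E_2$-page is the kernel of $d_1$. We calculate this kernel one support at a time.

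Let $\cD$ be small, with $m$ blocks, and let $T$ be a spanning tree of type $\cD$. A tree $U$ that contracts to $T$ along one edge is obtained either by splitting a vertex of genus $2$ into two of genus $1$
or by adding a rational vertex. In the first case $f(X_U)$ is a proper subvariety of $S_{\cD}$, so the corresponding component of $d_1$ vanishes on $\Q_{S_{\cD}}[\delta(\cD)]$.
In the second case, over a general point of $S_{\cD}$ this component is the restriction map on $\HH^0$ of connected fibers. The equations for the kernel are thus exactly \eqref{eqn:cocycle}, and
\[\bigoplus_{s+b=2g-1} E_2^{s,b} = \bigoplus_{\text{$\cD$ small}} \Q_{S_{\cD}}[\delta(\cD)] \otimes Z(\cD).\]
Lemmas \ref{lemma:euler} and \ref{lemma:formula} and \ref{lemma:count} now give
\[\beta_{4g-5}(g) = \sum_{a_1+2a_2=g} \frac{(a_1+a_2-1)!}{a_1!\, a_2!\, 12^{a_1}\, 1440^{a_2}}.\]
This is the coefficient of $x^g$ in $-\log(1 - x/12 - x^2/1440)$. The theorem follows from the factorization
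\[1 - \frac{x}{12} - \frac{x^2}{1440} = \left(1-\frac{5+\sqrt{35}}{120}\,x\right)\left(1-\frac{5-\sqrt{35}}{120}\,x\right).\qedhere\]
\end{proof}

\end{document}
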